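\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\xx}{\langle x\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Sharp decay with a magnetic potential]{Sharp decay estimates for the wave, Dirac and Schr\"odinger equations with a large rough magnetic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

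\begin{abstract}
We consider $H=-(\nabla+iA)^2+V$ on $\R^3$ with large, rough, possibly matrix valued potentials. The electric potential is in the global Kato class, and the magnetic field satisfies the scale invariant condition
\[
\sup_{\ell}\int\frac{|B(x)|}{\dist(x,\ell)}\,dx<\infty,
\]
where $\ell$ runs over all lines. In the absence of positive eigenvalues and of zero energy states, the wave, massless Dirac and Schr\"odinger flows obey the same $L^1$--$L^\infty$ estimates as the free ones, with no further loss of derivatives. For the Schr\"odinger flow, no weaker norm on the size of $B$ gives such a bound. The proof rests on an exact, gauge covariant expansion of the resolvent in which the field is never differentiated.
\end{abstract}

\maketitle

\section{Introduction}

A free wave on $\R\times\R^3$ with data $(0,g)$ is bounded by $C|t|^{-1}\|\nabla g\|_{L^1}$, and the free Schr\"odinger group maps $L^1$ to $L^\infty$ with norm $C|t|^{-3/2}$. Much of the nonlinear theory rests on these estimates, so one would like to know which perturbations preserve them. For an electric potential the picture is fairly complete. After \cite{JSS}, \cite{RS}, \cite{DP} and many other works, Beceanu and Goldberg \cite{BG1}, \cite{BG2} proved both estimates for large potentials in the global Kato class.

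Less is known for the magnetic operator
\begin{equation}\label{eq.H}
H=-\nabla_A^2+V(x),\qquad \nabla_A=\nabla+iA(x).
\end{equation}
Strichartz estimates hold for large, almost critical potentials \cite{EGS}, but pointwise decay is harder. D'Ancona and Fanelli \cite{DF} obtained the rate $t^{-1}$ for the wave equation with small potentials, losing two derivatives of $g$ in a weighted $L^2$ norm. They conjectured that one derivative is enough. Cardoso, Cuevas and Vodev \cite{CCV} treated large potentials at high frequency, with one derivative too many, and conjectured that this loss can be removed when $A\in C^1_0$. The first $L^1$--$L^\infty$ estimate for the Schr\"odinger group with a general short range $A$, together with related wave estimates, is due to Beceanu and Kwon \cite{BK}. They need four derivatives of $A$, two of $V$, logarithmically reinforced norms, and a zero energy condition both on $H$ and on the operator with the opposite perturbation.

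Here we prove the free estimates for large potentials, under a scale invariant condition on the size of the magnetic field. This settles both conjectures in three dimensions.

We first fix the notation. The potentials $A_1,A_2,A_3,V$ take values in the Hermitian $N\times N$ matrices. The magnetic field is $B=\curl A+iA\times A$, which is $\curl A$ when $N=1$. Set
\[
\|f\|_{\cK}=\sup_{x}\int\frac{|f(z)|}{|x-z|}\,dz,\qquad
\|f\|_{\cL}=\sup_{\ell}\int\frac{|f(z)|}{\dist(z,\ell)}\,dz,
\]
where $\ell$ runs over the lines of $\R^3$. Let $\cK_0$, $\cL_0$ be the closures of $C_0^\infty$ in these norms. Both norms are invariant under $f\mapsto\mu^2f(\mu x)$. We write $A\in\cA$ if $\curl A,\dv A\in\cL_0$ and the mean of $|A|$ over $\{|x|<r\}$ tends to $0$ as $r\to\infty$, and we put
\[
\|A\|_{\cA}=\|\curl A\|_{\cL}+\|\dv A\|_{\cL}.
\]
For $N=1$ this is a condition on the field alone, since the Coulomb potential of any divergence free $B\in\cL_0$ is in $\cA$.

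Let $P_c$ be the spectral projection of $H$ on $(0,\infty)$, and let
\[
E(t)=\frac{\sin(t\sqrt H)}{\sqrt H}P_c .
\]
Our spectral assumption is the following.
\begin{itemize}
\item[(S)] $H$ has no positive eigenvalue, and $Hu=0$ has no nonzero solution $u\in H^1_{loc}$ with $\xx u\in L^\infty$.
\end{itemize}

\begin{theorem}\label{th.1}
Let $A\in\cA$, $V\in\cK_0$, and assume \emph{(S)}. Then the spectrum of $H$ in $[0,\infty)$ is absolutely continuous. The kernel of $E$ is a measure in $t$, and
\begin{equation}\label{eq.ker}
\int_\R(|t|+|x-y|)\,|E|(dt,x,y)\le C\qquad\text{for a.e. }x,y.
\end{equation}
Moreover, for $g\in C_0^\infty$, $f\in H^1$ with $Hf\in L^1$, $\varphi\in C_0^\infty(0,\infty)$ and $j\in\mathbb Z$,
\begin{align}
\|E(t)g\|_{L^\infty}&\le C|t|^{-1}\|\nabla|g|\,\|_{L^1},\label{eq.sin}\\
\|\cos(t\sqrt H)P_cf\|_{L^\infty}&\le C|t|^{-1}\|Hf\|_{L^1},\label{eq.cos}\\
\|e^{it\sqrt H}\varphi(2^{-j}\sqrt H)P_c\|_{L^1\to L^\infty}&\le C_\varphi 2^{2j}|t|^{-1},\label{eq.half}\\
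\|e^{-itH}P_c\|_{L^1\to L^\infty}&\le C|t|^{-3/2}.\label{eq.schr}
\end{align}
If $\|A\|_\cA+\|V\|_\cK$ is small, then \emph{(S)} can be dropped and $P_c=I$. In all cases, \eqref{eq.half} holds for large $j$ without \emph{(S)}.
\end{theorem}

\begin{remark}\label{rem.class}
Let $w_\beta(x)=|x|(1+|\log|x||)^\beta$, $\beta>1$. A potential $A$ vanishing at infinity is in $\cA$ in each of the following cases (see the Appendix):
\begin{itemize}
\item[(a)] $|\nabla A|\le C/(|x|w_\beta)$, with any constant $C$;
\item[(b)] $A$ is compactly supported and $\nabla A\in L^p$ for some $p>2$;
\item[(c)] $\nabla A\in L^{3/2}$ and $\nabla^2A\in L^1$.
\end{itemize}
Since $|\nabla|g||\le\min(|\nabla g|,|\nabla_Ag|)$, case (a) gives the estimate conjectured in \cite{DF}, with no weight and no smallness; see also Theorem \ref{th.4}. Case (b), with the last assertion of Theorem \ref{th.1}, gives the estimate conjectured in \cite[(1.25)]{CCV}. Case (c) contains the magnetic potentials of \cite{BK}, whose electric potentials lie in $\cK_0$.
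\end{remark}

\begin{remark}
The second half of (S) holds whenever $V\ge0$. Indeed, if $\chi_r$ is a cutoff at radius $r$, then $\|\nabla_A(\chi_ru)\|_{L^2}^2\le\|\,|\nabla\chi_r|u\|^2_{L^2}=O(1/r)$, so $u=0$. The first half holds if $N=1$ and $B,V$ are bounded and $o(1/|x|)$ at infinity \cite[Theorem 1.3]{AHK}; see \cite{KT} for rougher coefficients. Thus for $N=1$, $V\ge0$ and $|B|+V\le C\xx^{-2}\log^{-\beta}(2+|x|)$, all the estimates hold unconditionally. We do not prove that positive eigenvalues are absent in the whole class. As in \cite{BG1}, this remains a hypothesis.
\end{remark}

Matrix potentials allow us to treat the massless Dirac operator $\D=-i\sum\alpha_j\partial_j$ with a general perturbation.

\begin{theorem}\label{th.2}
Let $M=M^*$ be a $4\times4$ matrix potential with $\nabla M\in\cL_0$, such that the mean of $|M|$ over $\{|x|<r\}$ tends to $0$ as $r\to\infty$. Assume that $\|\nabla M\|_\cL$ is small, or that $(\D+M)^2$ satisfies \emph{(S)}. Then for $f\in C_0^\infty$
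\[
\|e^{-it(\D+M)}f\|_{L^\infty}\le C|t|^{-1}\|\nabla^2f\|_{L^1}.
\]
\end{theorem}

This is the free estimate. It applies to the small potentials of \cite[Theorem 1.2]{DF}, where three derivatives and a weight are needed. For low energy estimates in the presence of zero modes, see \cite{GL}.

The next result shows that the norm $\cL$ is forced by the problem. For $N=1$ let
\[
C(A)=\sup_{t>0}t^{3/2}\|e^{it\nabla_A^2}\|_{L^1\to L^\infty}.
\]

\begin{theorem}\label{th.3}
There is $c>0$ such that for every continuous function $b\ge0$
\[
\sup\{C(A):\ A\in C_0^\infty(\R^3;\R^3),\ |\curl A|\le b\}\ge c\|b\|_\cL .
\]
For any $\alpha<1$ and $\epsilon>0$, the supremum may be restricted to potentials supported in $\{b>0\}$ with $\|A\|_{C^\alpha}+\|\dv A\|_{L^\infty}\le\epsilon$.
\end{theorem}

\begin{remark}
Taking $b$ concentrated on a thin tube, we see that the constant in \eqref{eq.schr} is not controlled by $\|B\|_\cK$, by $\|B\|_{L^p}$ with $p<2$, or by $\|A\|_{C^\alpha}$ with $\alpha<1$. This is so even when these norms are small and the support is fixed. The same holds for \eqref{eq.ker}, which implies \eqref{eq.schr}. We do not claim that $\cL$ is optimal for \eqref{eq.sin}--\eqref{eq.half} taken alone.
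\end{remark}

The hypothesis in \cite[Theorem 1.1]{DF} bounds only the derivatives $\partial_jA_j$, although the full gradient appears in Section 3 of that paper. As stated, it gives no control of $B$. Our last result covers that case too. Let $(\varphi_j)_{j\ge0}$ be a nonhomogeneous Littlewood--Paley partition of unity, and let
\[
X_0=L^2(w_\beta\,dx),\quad X_1=L^2(\xx^2w_\beta\,dx),\quad X_2=L^2(\xx^2(1+w_\beta)\,dx).
\]

\begin{theorem}\label{th.4}
Let $N=1$ and assume
\[
|A|\le \frac{C_0}{\xx w_\beta},\qquad |\dv A|+|V|\le\frac{C_0}{|x|w_\beta}
\]
with $C_0$ small. Then, with $g_j=\varphi_j(\sqrt H)g$,
\[
\|E(t)g\|_{L^\infty}\le\frac C{|t|}\sum_{j\ge0}\min\big(2^j\|g_j\|_{X_1},\ 2^{j/2}\|g_j\|_{X_2}\big).
\]
\end{theorem}

The estimate in \cite{DF} has $2^{2j}\|g_j\|_{X_1}$. The factor $2^{j/2}$ is optimal already for $H=-\Delta$, as one sees at $t=1$, $x=0$ by taking $g$ to be a thin bump around the unit sphere.

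\begin{remark}
In the usual Born series each factor $A\cdot\nabla$ costs a derivative. We replace it by a sum over broken lines (Proposition \ref{prop.exp}). Along each segment $A$ enters through a unitary parallel transport, and at each corner one finds $B$ divided by the angle of deflection.

The first term is the familiar Kirchhoff--Hadamard parametrix, see e.g. \cite{KR}. The corner factor was suggested by the boundary diffraction wave of Rubinowicz \cite{Ru} and by the twistor treatment of self-dual fields \cite{At}. The computation uses the $\eth$ operator of \cite{NP}. Lemma \ref{lem.path} is a version for rays of the Kato class estimate of \cite{RS}. The use of Wiener's lemma comes from \cite{BG1}, \cite{BG2} and \cite{BK}, and the oscillating potentials of Theorem \ref{th.3} are modelled on \cite{GV}.
\end{remark}

\section{The perturbed operator}\label{sec.self}

Let $Jf=|x|^{-2}*|f|$. We prove in the Appendix that
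\begin{equation}\label{eq.J}
\|f\|_\cK\le\|f\|_\cL,\qquad \sup_\ell\int_\ell Jf\le\pi\|f\|_\cL,\qquad
\|(Jf)^2\|_\cL\le C\|f\|_\cL^2 .
\end{equation}
We also prove that each $A\in\cA$ satisfies $|A|\le CJ(|\curl A|+|\dv A|)$ and is a limit in $\cA$ of Hermitian $C_0^\infty$ potentials. Hence $|A|^2$ and $B$ belong to $\cL_0$ and depend continuously on $A\in\cA$.

By Schur's test, $\int|V||u|^2\le(4\pi)^{-1}\|V\|_\cK\|\nabla u\|_{L^2}^2$. Thus $|A|^2$ and $V\in\cK_0$ are form bounded with respect to $-\Delta$, with relative bound zero. The form $\|\nabla_Au\|_{L^2}^2+(Vu,u)$ is therefore closed and semibounded on $H^1$, and it defines the self-adjoint operator \eqref{eq.H}. Convergence of $(A,V)$ in $\cA\times\cK_0$ implies norm resolvent convergence, and $H\ge0$ if $\|V\|_\cK\le4\pi$. We write
\[
R(\lambda)=(H-\lambda^2)^{-1},\qquad\im\lambda>0,
\]
and denote by $R_0(\lambda)$ the free resolvent, whose kernel is $e^{i\lambda|x-y|}/(4\pi|x-y|)$.

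For smooth $A$, let $U(x,y)$ be the parallel transport along the segment from $y$ to $x$:
\[
\tfrac d{ds}U(y+sv,y)=-i\,v\cdot A(y+sv)\,U(y+sv,y),\qquad U(y,y)=I.
\]
It is unitary, so Duhamel's formula and \eqref{eq.J} give
\begin{equation}\label{eq.U}
\sup_{x,y}|U_A(x,y)-U_{A'}(x,y)|\le C\|A-A'\|_\cA .
\end{equation}
This defines $U$ for all $A\in\cA$ by continuity.

\section{An exact expansion of the resolvent}

Dot and cross products are extended bilinearly to $\mathbb C^3$. For distinct unit vectors $\omega,\omega'$ define
\begin{equation}\label{eq.q}
\mathbf q(\omega,\omega')=\frac{\omega-\omega'-i\,\omega\times\omega'}{1-\omega\cdot\omega'},
\qquad\text{so that}\quad|\mathbf q|\le\frac3{|\omega-\omega'|}.
\end{equation}
To a broken line with vertices $z_0=y,z_1,\dots,z_n,z_{n+1}=x$ we attach
\[
v_j=z_{j+1}-z_j,\qquad\omega_j=\frac{v_j}{|v_j|},\qquad L=\sum_{j=0}^n|v_j|,
\]
\[
\Gamma_j=\frac{U(z_{j+1},z_j)}{4\pi|v_j|},\qquad
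Q_j=V(z_j)+\mathbf q(\omega_j,\omega_{j-1})\cdot B(z_j).
\]
Let $S_n(\lambda)$ be the operator with kernel
\begin{equation}\label{eq.Sn}
(-1)^n\int e^{i\lambda L}\,\Gamma_nQ_n\Gamma_{n-1}\cdots Q_1\Gamma_0\,dz_1\cdots dz_n .
\end{equation}
When $B,V\in\cL_0$, the integral converges absolutely by Lemma \ref{lem.path} below.

\begin{proposition}\label{prop.exp}
Let $A,V\in C_0^\infty$. For all large $\kappa>0$ and all $f\in C_0^\infty$ we have $R(i\kappa)f=\sum_{n\ge0}S_n(i\kappa)f$.
\end{proposition}

\begin{proof}
For a function $\psi(x,\omega)$ on $\R^3\times\mathbb S^2$ let $\av\psi$ be its mean in $\omega$. Put
\[
Z=\omega\cdot\nabla_A,\qquad X=Z+\kappa,\qquad
\mathcal C\psi(x,\omega)=\frac1{4\pi}\int\mathbf q(\omega,\omega')\cdot B(x)\,\psi(x,\omega')\,d\omega' .
\]
We shall solve the transport equation
\begin{equation}\label{eq.tr}
X^2\psi+V\av\psi+\mathcal C\psi=f(x)
\end{equation}
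and show that $u=\av\psi$ solves $(H+\kappa^2)u=f$.

\emph{Step 1: calculus on the sphere.} We lift functions of $\omega$ to the group of oriented orthonormal frames $(e_1,e_2,\omega)$, and let $\av\cdot$ denote the Haar mean. Let $m=e_1+ie_2$. Let $L_k$ be the invariant vector field that rotates $\omega$ towards $e_k$, and let $\eth=L_1+iL_2$, $\bar\eth=L_1-iL_2$. Then
\[
\eth\omega=m,\qquad\eth m=0,\qquad\eth\bar m=-2\omega,\qquad\av{\eth h}=0,
\]
and $\eth\bar\eth=\Delta_{\mathbb S^2}$ on functions of $\omega$.

Let $\mathcal G$ be the operator on $\mathbb S^2$ with kernel $(4\pi)^{-1}\log(1-\omega\cdot\omega')$, so that $\Delta_{\mathbb S^2}\mathcal G\psi=\psi-\av\psi$. Since $m(\bar m\cdot\omega')=\omega'-(\omega\cdot\omega')\omega+i\omega\times\omega'$, we have $\mathbf q=\omega+m\,\bar\eth\log(1-\omega\cdot\omega')$. Hence
\[
\mathcal C\psi=\omega\cdot B\av\psi+m\cdot B\,\bar\eth\mathcal G\psi .
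\]
In particular $\mathcal C$ is bounded on $H^4(\R^3\times\mathbb S^2)$, and
\begin{equation}\label{eq.C}
\eth\,\mathcal C\psi=m\cdot B\,\psi,\qquad\av{\mathcal C\psi}=-\av{\omega\cdot B\,\psi}.
\end{equation}
For the second identity, note that the mean of $\mathbf q(\cdot,\omega')$ is parallel to $\omega'$ by symmetry, and that $\omega'\cdot\mathbf q=-1$.

\emph{Step 2: solution of \eqref{eq.tr}.} For $k=1,2$,
\[
X^{-k}\psi(x,\omega)=\int_0^\infty r^{k-1}e^{-\kappa r}U(x,x-r\omega)\psi(x-r\omega,\omega)\,dr .
\]
The derivatives of $U(x,x-r\omega)$ grow at most polynomially in $r$. So $X^{-2}$ has norm $O(\kappa^{-2})$ on $H^4$, and for large $\kappa$ a Neumann series solves \eqref{eq.tr} in $H^4$. Since $r\,dr\,d\omega=dz/|x-z|$ for $z=x-r\omega$, the mean of its $n$th term is $S_n(i\kappa)f$.

\emph{Step 3: the equation for $u$.} Let $Y=m\cdot\nabla_A$ and $\bar Y=\bar m\cdot\nabla_A$. From $[a\cdot\nabla_A,a'\cdot\nabla_A]=i(a\times a')\cdot B$ and $\omega\times m=-im$ we get
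\[
[X,Y]=m\cdot B,\qquad\nabla_A^2=Z^2+\bar YY+\omega\cdot B .
\]
Also $[\eth,X]=Y$ and $[\eth,\bar Y]=-2Z$. By \eqref{eq.tr} and \eqref{eq.C}, $\eth X^2\psi=-m\cdot B\psi$. Therefore
\[
X(\eth X\psi+Y\psi)=\eth X^2\psi+[X,Y]\psi=0 .
\]
Since $Z$ is skew-symmetric, $X$ is injective, and so $Y\psi=-\eth X\psi$. It follows that $\av{\bar YY\psi}=-\av{\bar Y\eth X\psi}=-2\av{ZX\psi}$. Using $Z^2-2ZX=\kappa^2-X^2$, then \eqref{eq.tr} and \eqref{eq.C}, we find
\[
\nabla_A^2u=\kappa^2u-\av{X^2\psi}+\av{\omega\cdot B\psi}=\kappa^2u+Vu-f .
\]
As $u\in H^2$, this means $u=R(i\kappa)f$.
\end{proof}

\section{Resolvent estimates}

\subsection{Sums over broken lines}

A \emph{kernel} is a family $K(dt,x,y)$ of matrix valued measures on $\R$, Borel in $(x,y)$. We write $\widehat K(\lambda)=\int e^{i\lambda t}K(dt)$. A \emph{majorant} is a positive scalar kernel $P$, carried by $t\ge|x-y|$, such that
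\begin{equation}\label{eq.maj}
\int P(dt,x,y)g(y)\,dy\le\Big(\int P([t,\infty),x,y)\,|\nabla g(y)|\,dy\Big)dt
\end{equation}
for all $x$ and all compactly supported Lipschitz $g\ge0$. Define
\[
\tn K=\inf\Big\{\sup_{x\ne y}\int t\,P(dt,x,y):\ P\text{ is a majorant, }|K|\le P\Big\},
\]
and let $\cX$ be the space of kernels with $\tn K<\infty$. Sums of majorants are majorants, so absolutely convergent series converge in $\cX$.

By \eqref{eq.maj}, the measure $\int K(dt,x,y)g(y)dy$ has a density $K(t)g(x)$, and
\begin{equation}\label{eq.X}
\int(t+|x-y|)|K|(dt,x,y)\le2\tn K,\qquad t\,|K(t)g(x)|\le\tn K\,\|\nabla|g|\,\|_{L^1}.
\end{equation}

\begin{lemma}\label{lem.prod}
If $K,K'\in\cX$ and $\|V\|_\cK<\infty$, then $\widehat K'V\widehat K=\widehat K''$ with $\tn{K''}\le2\|V\|_\cK\tn K\,\tn{K'}$.
\end{lemma}

\begin{proof}
Use $\int P'(\cdot,x,z)*P(\cdot,z,y)|V(z)|\,dz$, where $*$ is convolution in $t$. It inherits \eqref{eq.maj} from $P$. Its first moment is at most the product of the bounds for the first moments of $P$ and $P'$, times $\int|V(z)|(|x-z|^{-1}+|z-y|^{-1})\,dz$.
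\end{proof}

We use this lemma to add a small potential $V$. If $R(i\kappa)$ has kernel bounded by $C_0/|x-y|$ and $C_0\|V\|_\cK<1$, then $\||V|^{1/2}R(i\kappa)|V|^{1/2}\|<1$ by Schur's test. Hence
\begin{equation}\label{eq.born}
(H+V+\kappa^2)^{-1}=\sum_{n\ge0}(-1)^nR(i\kappa)\big(VR(i\kappa)\big)^n .
\end{equation}

Given a broken line, let $\gamma_0=\{y\}$. For $j\ge1$ let $\gamma_j=\{z_j+s\omega_{j-1}:s\ge0\}$ be the ray that prolongs the segment arriving at $z_j$. Put
\[
d_j=\dist(z_{j+1},\gamma_j),\qquad h_j=|v_j||\omega_j-\omega_{j-1}|.
\]
Then $d_j\le|v_j|$ and $d_j\le h_j\le2|v_j|$. By \eqref{eq.q},
\begin{equation}\label{eq.GQ}
|\Gamma_j||Q_j|\le C\,(|V(z_j)|+|B(z_j)|)/d_j .
\end{equation}

\begin{lemma}\label{lem.path}
Let $F$ be a function of the broken line with
\[
|F|\le p:=\frac{b_1(z_1)\,b_2(z_2;\gamma_1)\cdots b_n(z_n;\gamma_{n-1})}{d_0d_1\cdots d_n}.
\]
Assume $\|b_1\|_\cL\le\beta_1$, and $\|b_j(\cdot;\gamma)\|_\cL\le\beta_j$ for every ray $\gamma$. Then $\int e^{i\lambda L}F\,dz_1\cdots dz_n=\widehat K(\lambda)$ with $\tn K\le6^n\beta_1\cdots\beta_n$.
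\end{lemma}

\begin{proof}
\emph{Step 1: a geometric inequality.} Let $\gamma$ be the point $y$ or a ray issuing from $y$, and let $\gamma'=\{y+s(z-y):s\ge1\}$. Write $d$ for $\dist$. We claim that
\begin{equation}\label{eq.geo}
\frac{|x-z|+|z-y|}{|x-y|}\cdot\frac{d(x,\gamma)}{d(z,\gamma)\,d(x,\gamma')}
\le\frac3{d(z,\gamma)}+\frac3{d(z,[y,x])}.
\end{equation}

If $|x-z|>|x-y|$, then $(x-z)\cdot(z-y)<0$, so $d(x,\gamma')=|x-z|$. Also $|x-z|+|z-y|\le3|x-z|$ and $d(x,\gamma)\le|x-y|$, and \eqref{eq.geo} follows.

If $|x-z|\le|x-y|$, the first factor is at most $3$. Let $x'=y+s(z-y)$ be the point of $\gamma'$ nearest to $x$. Since $\gamma$ is invariant under dilations about $y$,
\[
d(x,\gamma)\le d(x,\gamma')+s\,d(z,\gamma).
\]
The point $y+(x-y)/s$ lies on $[y,x]$, at distance $|x-x'|/s$ from $z$. Hence $s/d(x,\gamma')\le1/d(z,[y,x])$, and \eqref{eq.geo} follows again.

\emph{Step 2: the first moment.} Let $L'$ be the length of the broken line with $z_n$ deleted. Then $L/L'\le(|v_{n-1}|+|v_n|)/|x-z_{n-1}|$. Apply \eqref{eq.geo} with $z_{n-1},z_n,\gamma_{n-1}$ in place of $y,z,\gamma$. Points, segments and rays are contained in lines, so
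\[
\int\frac{L\,b_n}{d_{n-1}d_n}\,dz_n\le6\beta_n\frac{L'}{d(x,\gamma_{n-1})}.
\]
For $n=0$ we have $L/d_0=1$. By induction, $\int Lp\,dz\le6^n\beta_1\cdots\beta_n$.

\emph{Step 3: the majorant.} Let $K$ and $P$ be the images of $F\,dz$ and $p\,dz$ under $L$. It remains to check \eqref{eq.maj}. Write $y=z_1-r\omega_0$. Then $p=p'/r$ and $L=L''+r$, where $p'$ and $L''$ do not depend on $r$. For an interval $\Delta$,
\[
\int P(\Delta,x,y)g(y)\,dy=\int p'\int_0^\infty1_\Delta(L''+r)\,r\,g(z_1-r\omega_0)\,dr\,d\omega_0\,dz .
\]
Now insert $r\,g(z_1-r\omega_0)\le\int_r^\infty r'|\nabla g|(z_1-r'\omega_0)\,dr'$. The result is at most $\int_\Delta\int P([t,\infty),x,y)|\nabla g(y)|\,dy\,dt$.
\end{proof}

\begin{proposition}\label{prop.small}
If $\|A\|_\cA+\|V\|_\cK$ is small enough, there is $K\in\cX$ such that $R(\lambda)=\widehat K(\lambda)$ for $\im\lambda>0$.
\end{proposition}

\begin{proof}
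Let $V=0$. By \eqref{eq.GQ} and Lemma \ref{lem.path}, $S_n$ is the transform of a kernel of norm at most $(C\|B\|_\cL)^n$, so the series converges in $\cX$. For $A\in C_0^\infty$ its sum is $R(\lambda)$, by Proposition \ref{prop.exp} and analytic continuation. Each $S_n$ depends continuously on $A\in\cA$, by \eqref{eq.U} and Lemma \ref{lem.path}, so the identity extends to all small $A$. To add $V$, use \eqref{eq.born}, Lemma \ref{lem.prod} and analytic continuation.
\end{proof}

\subsection{Large potentials at high frequency}

Small deflections contribute little to \eqref{eq.Sn}, while at the other corners the phase is not stationary. This gives the following result.

\begin{proposition}\label{prop.high}
Let $A\in\cA$, $V\in\cK_0$. There are $\Lambda\ge1$, $\delta>0$ and kernels $K_k\in\cX$, carried by $t\ge\delta$ when $k\ge1$, such that $\sum_k\Lambda^{-k}\tn{K_k}<\infty$ and
\begin{equation}\label{eq.high}
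R(\lambda)=\sum_{k\ge0}\lambda^{-k}\widehat K_k(\lambda),\qquad\im\lambda>0,\quad|\lambda|>\Lambda .
\end{equation}
\end{proposition}

\begin{proof}
We first take $V\in C_0^\infty$. We prove the statement with $\sum\Lambda^{-k}\tn{K_k}\le C_*$, where $C_*$ depends only on upper bounds for $\|B\|_\cL$ and $\|V\|_\cK$.

The terms $S_0,S_1,S_2$ obey such a bound. Indeed, after expanding the $Q_j$, the integral factors at each vertex carrying $V$, and Lemmas \ref{lem.prod} and \ref{lem.path} apply. We shall make the total contribution of the terms $n\ge3$ at most $1$.

\emph{Step 1: regular and small factors.} Put $\mathbf B=(V,B)$ and $\mathbf Q=(1,\mathbf q)$. The amplitude in \eqref{eq.Sn} is a product $\tau_{n+1}\tau_n\cdots\tau_1$. Here $\tau_1=\mathbf B(z_1)\Gamma_0$ is a column, $\tau_{n+1}=\Gamma_n\mathbf Q(\omega_n,\omega_{n-1})$ is a row, and
\[
(\tau_j)_{ab}=\mathbf B_a(z_j)\,\Gamma_{j-1}\,\mathbf Q_b(\omega_{j-1},\omega_{j-2}),\qquad2\le j\le n .
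\]
We have $|\tau_j|\le C|\mathbf B(z_j)|/d_{j-1}$ for $j\le n$, and $|\tau_{n+1}|\le C/d_n$. Below, $C_1$ denotes constants depending only on $\|\mathbf B\|_\cL$.

Given $\epsilon\in(0,1)$, approximate $A$ by a $C_0^\infty$ potential whose $\mathbf B^\circ$ and $U^\circ$ satisfy $\|\mathbf B-\mathbf B^\circ\|_\cL+\sup|U-U^\circ|<\epsilon$. Let $\Omega$ be a ball containing the support of $\mathbf B^\circ$. Fix a smooth $\eta:[0,\infty)\to[0,1]$ with $\eta=0$ on $[0,2]$ and $\eta=1$ on $[3,\infty)$. For $2\le j\le n$, define $\tau_j^\circ$ like $\tau_j$, but with $\mathbf B^\circ,U^\circ$ and with the extra factor $\eta(h_{j-1}/\delta)$. Then $|\tau_j-\tau_j^\circ|\le Cb'(z_j;\gamma_{j-1})/d_{j-1}$, where
\[
b'(\cdot;\gamma)=|\mathbf B-\mathbf B^\circ|+\epsilon|\mathbf B^\circ|+|\mathbf B^\circ|1_{\{\dist(\cdot,\gamma)<3\delta\}} .
\]
By \eqref{eq.Lp} we can fix $\delta$ so that $\|b'(\cdot;\gamma)\|_\cL\le C_1\epsilon$ for all rays $\gamma$.

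Let $\nu=\lfloor(n-1)/2\rfloor$. For $j=2,4,\dots,2\nu$ write
\[
\tau_{j+1}\tau_j=\tau_{j+1}^\circ\tau_j^\circ+\big[(\tau_{j+1}-\tau^\circ_{j+1})\tau_j+\tau^\circ_{j+1}(\tau_j-\tau_j^\circ)\big].
\]
We call the first term a regular pair. In Lemma \ref{lem.path}, the bracket contributes a factor $C_1\epsilon$.

\emph{Step 2: integration by parts.} For $j=2,4,\dots,2\nu$ use polar coordinates $z_j=z_{j+1}-r_j\omega_j$. Freeze the directions $\omega_j$ and the remaining vertices. Then $r_j$ occurs in the amplitude only through $\tau_{j+1}\tau_j$. The length $L$ is a sum of functions of the single variables $r_j$, and
\[
\partial_{r_j}L=1-\omega_j\cdot\omega_{j-1}=h_j^2/(2r_j^2).
\]
On the support of a regular pair we have $z_j,z_{j+1}\in\Omega$ and $h_{j-1},h_j\ge2\delta$. Hence $|v_{j-1}|\ge\delta$, $\delta\le r_j\le\operatorname{diam}\Omega$, and $\partial_{r_j}L\ge c_\epsilon>0$. Therefore
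\[
\int e^{i\lambda L}\tau^\circ_{j+1}\tau^\circ_j\,r_j^2\,dr_j=\frac i\lambda\int e^{i\lambda L}\,\partial_{r_j}\Big(\frac{r_j^2\,\tau^\circ_{j+1}\tau^\circ_j}{\partial_{r_j}L}\Big)dr_j .
\]

On this support $\tau^\circ_{j+1}$, $1/\partial_{r_j}L$ and their $r_j$ derivatives are bounded by a constant $C_\epsilon$. The gradient of $U^\circ$ is bounded. The formula
\[
\frac{\mathbf q(v/|v|,\omega')}{|v|}=\frac{2(v-|v|\omega'-iv\times\omega')}{|v-|v|\omega'|^2}
\]
then shows that $|\tau_j^\circ|+|\partial_{r_j}\tau_j^\circ|\le C_\epsilon/h_{j-1}$. So each regular pair can be replaced by $\lambda^{-1}$ times an amplitude bounded by
\[
C_\epsilon1_\Omega(z_j)1_\Omega(z_{j+1})/(d_{j-1}d_j)
\]
and supported where $L\ge\delta$.

\emph{Step 3: summation.} Collecting the terms with $k$ regular pairs, we obtain $S_n=\sum_{k\le\nu}\lambda^{-k}\widehat K_{n,k}$. By Lemma \ref{lem.path},
\[
\sum_k\Lambda^{-k}\tn{K_{n,k}}\le C_1(C_1\epsilon+C_\epsilon/\Lambda)^\nu .
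\]
Since $\nu\ge1$, the sum over $n\ge3$ is at most $1$ if we choose $\epsilon$ small and then $\Lambda$ large, with $\Lambda^2>\|V\|_{L^\infty}$.

These bounds hold, with the same $\mathbf B^\circ,U^\circ,\delta,\Lambda$, for all potentials close to $A$ in $\cA$. For the $C_0^\infty$ ones, Proposition \ref{prop.exp} and analytic continuation give $R=\sum S_n$ in the region of \eqref{eq.high}. Passing to the limit term by term, we get \eqref{eq.high} for $A$.

\emph{Step 4: general $V$.} Let $C_*$ correspond to the bounds $\|B\|_\cL$ and $\|V\|_\cK+1$. Split $V=V'+V''$ with $V'\in C_0^\infty$ and $\|V''\|_\cK\le\min(1,1/(4C_*))$. Insert \eqref{eq.high} for $V'$ into the Born series \eqref{eq.born} for $V''$, and collect powers of $1/\lambda$. By Lemma \ref{lem.prod}, the $n$th Born term contributes at most $2^{-n}C_*$ to $\sum\Lambda^{-k}\tn{K_k}$. The support property is preserved. Finally, enlarge $\Lambda$ so that $H>-\Lambda^2$, and continue analytically.
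\end{proof}

\subsection{The limiting absorption principle and bounded frequencies}

Split $A=A^{0}+A^{1}$ and $V=V^{0}+V^{1}$, where $A^0,V^0$ are smooth and supported in $\{|x|<r_0\}$, and Proposition \ref{prop.small} applies to $A^1,V^1$. Let $H_1$ be the operator with potentials $A^1,V^1$. Its resolvent is $R_1=\widehat E_1$ with $E_1\in\cX$. By \eqref{eq.X}, for $\im\lambda\ge0$,
\begin{equation}\label{eq.R1}
|R_1(\lambda)(x,y)|\le C/|x-y|,\qquad|\partial_\lambda R_1(\lambda)(x,y)|\le C .
\end{equation}
To avoid differentiating $R_1$ in space, we compare resolvents instead of operators. Fix $\kappa=\Lambda+1$ and let
\[
G=R(i\kappa),\qquad G_1=R_1(i\kappa),\qquad D=G-G_1 .
\]

\begin{lemma}\label{lem.D}
The kernels of $G$ and $G_1$ are bounded by $Ce^{-|x-y|}/|x-y|$, and $|D(x,y)|\le Ce^{-|x|-|y|}/|x-y|$ almost everywhere.
\end{lemma}

\begin{proof}
By \eqref{eq.high} and uniqueness of the Laplace transform, the kernel of $\sin(t\sqrt H)/\sqrt H$ for $t>0$ is
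\[
\mathcal E=K_0+\sum_{k\ge1}(-i)^k\frac{t_+^{k-1}}{(k-1)!}*K_k .
\]
It is carried by $t\ge|x-y|$, and $\int e^{-\Lambda t}|\mathcal E|(dt)\le C/|x-y|$. The same is true of $E_1$. This gives the first claim.

By finite speed of propagation, $\mathcal E-E_1$ vanishes for $t<|x|+|y|-2r_0$. Indeed, for smooth $A^1,V^1$ the difference of two solutions with the same data has its source in $\{|x|<r_0\}$, and the general case follows by resolvent convergence. Now use $D=\int e^{-\kappa t}(\mathcal E-E_1)(dt)$.
\end{proof}

In particular $D$ is compact, so the negative spectrum of $H$ is discrete. Let $\zeta=\lambda^2+\kappa^2$, so that $(I-\zeta G)^{-1}=I+\zeta R(\lambda)$, and similarly for $H_1$. Put $\Psi=(I+\zeta R)D$ and $\Psi_1=(I+\zeta R_1)D$. The resolvent identities for $G$ and $G_1$ read
\[
R=R_1+\Psi(I+\zeta R_1),\qquad\Psi=\Psi_1+\zeta\Psi_1\Psi .
\]
Let $\varrho=\xx^{-2}$ and $T(\lambda)=\zeta\varrho\Psi_1\varrho^{-1}$. By \eqref{eq.R1} and Lemma \ref{lem.D}, the kernel of $R_1D$ is bounded by $C\xx^{-1}e^{-|y|}$. So $T(\lambda)$ is Hilbert--Schmidt, and continuous in $\im\lambda\ge0$. Wherever $I-T(\lambda)$ is invertible on $L^2$, we get
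\begin{equation}\label{eq.low}
\begin{split}
R&=R_1+D+\Theta+\zeta(D+\Theta)R_1,\\
\Theta&=\zeta R_1D+\zeta\Psi_1\varrho^{-1}(I-T)^{-1}\varrho\Psi_1 .
\end{split}
\end{equation}

\begin{lemma}\label{lem.inv}
Under \emph{(S)}, the operator $I-T(\lambda)$ is invertible for every real $\lambda$.
\end{lemma}

\begin{proof}
By the Fredholm alternative it suffices to prove injectivity. Let $v=T(\lambda)v$, and put $u=\varrho^{-1}v$ and $\phi=\zeta Du$. Then $|\phi|\le Ce^{-|x|}$ and $u=\phi+\zeta R_1(\lambda)\phi$, so $|u|\le C\xx^{-1}$. By \eqref{eq.R1},
\begin{equation}\label{eq.lip}
\|R_1(\lambda+i\epsilon)\phi-R_1(\lambda)\phi\|_{L^\infty}\le C\epsilon .
\end{equation}
Hence the identity $(I-\zeta G_1)(I+\zeta R_1)\phi=\phi$ persists for real $\lambda$. It gives $u=\zeta G_1u+\phi=\zeta Gu$.

Let $\lambda\ne0$. Since $(u,\phi)=\zeta(u,Du)$ is real, $\im(R_1(\lambda)\phi,\phi)=0$. By \eqref{eq.lip},
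\[
2|\lambda|\epsilon\|R_1(\lambda+i\epsilon)\phi\|_{L^2}^2=|\im(R_1(\lambda+i\epsilon)\phi,\phi)|\le C\epsilon .
\]
Thus $u\in L^2$ and $Hu=\lambda^2u$, so $u=0$ by (S).

Let $\lambda=0$. The functions $u_n=\kappa^2G(1_{|x|<n}u)\in H^1$ are uniformly bounded and converge to $u$. They solve $(H+\kappa^2)u_n=\kappa^21_{|x|<n}u$, so they are bounded in $H^1_{loc}$ by Caccioppoli's inequality. Hence $u\in H^1_{loc}$ and $Hu=0$. Again $u=0$ by (S).
\end{proof}

So, under (S), the function $(R(\lambda)f,g)$ with $f,g\in C_0^\infty$ extends continuously to the real axis, and \eqref{eq.low} holds there.

If $f=\widehat\mu$ is a function of $\lambda\in\R$, let $[f]_0$ be the total variation of $\mu$, and let $[f]_1=[f]_0+[f']_0$. Both norms are submultiplicative, and $[\cdot]_0$ is invariant under affine changes of $\lambda$.

\begin{proposition}\label{prop.low}
Assume \emph{(S)}. For every $\chi\in C_0^\infty(\R)$,
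\[
[\chi\Theta(\cdot)(x,y)]_0\le C\xx^{-1}e^{-|y|},\qquad[\chi\Theta(\cdot)(x,y)]_1\le Ce^{-|y|}.
\]
\end{proposition}

\begin{proof}
The term $\zeta R_1D$ satisfies both bounds, by \eqref{eq.X} and Lemma \ref{lem.D}. Let $\mathfrak A$ be the Banach algebra of functions $F(\lambda)(x,y)$ with $[F(\cdot)(x,y)]_0\in L^2(dx\,dy)$, under composition of operators. By what we just said, $\chi T$ and $(\chi T)'$ belong to $\mathfrak A$ for every cutoff $\chi$.

Fix $\lambda_0\in\R$. Let $\chi_\sigma(\lambda)=\chi_1((\lambda-\lambda_0)/\sigma)$, where $\chi_1\in C_0^\infty$ equals $1$ near $0$. From
\[
T(\lambda)-T(\lambda_0)=(\lambda-\lambda_0)\int_0^1T'(\lambda_0+s(\lambda-\lambda_0))\,ds
\]
we get $\|\chi_\sigma(T-T(\lambda_0))\|_{\mathfrak A}\le C\sigma$ for $\sigma\le1$. The operator $\Xi=(I-T(\lambda_0))^{-1}$ is the identity plus a Hilbert--Schmidt operator. So for small $\sigma$ the series
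\[
\sum_{n\ge0}\big(\Xi\chi_\sigma(T-T(\lambda_0))\big)^n\Xi
\]
converges in $I+\mathfrak A$, and it equals $(I-T)^{-1}$ near $\lambda_0$. A partition of unity gives $\chi((I-T)^{-1}-I)\in\mathfrak A$. The same holds for the derivative, since $((I-T)^{-1})'=(I-T)^{-1}T'(I-T)^{-1}$.

It remains to bound the outer factors in \eqref{eq.low}. The $L^2(dz)$ norm of $[\chi\Psi_1(x,z)]_k\,\varrho(z)^{-1}$ is $O(\xx^{-1})$ for $k=0$ and $O(1)$ for $k=1$. That of $\varrho(z)[\chi\Psi_1(z,y)]_1$ is $O(e^{-|y|})$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Proof of Theorem \ref{th.1}}

Since the resolvent has continuous boundary values, the spectrum in $[0,\infty)$ is absolutely continuous. Stone's formula gives
\begin{equation}\label{eq.stone}
\varphi(H)P_c=\frac1{2\pi i}\int_\R\varphi(\lambda^2)\big(R(\lambda)-R(-\lambda)\big)\lambda\,d\lambda .
\end{equation}
In particular $\widehat E(\lambda)=R(\lambda)-R(-\lambda)$. For small potentials, \eqref{eq.ker} and \eqref{eq.sin} now follow from Proposition \ref{prop.small} and \eqref{eq.X}, and $P_c=I$ since $H\ge0$.

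In the general case, fix an even $\chi\in C_0^\infty$ equal to $1$ on $[-2\Lambda,2\Lambda]$, and let $m_k=(1-\chi)\lambda^{-k}$. Then $[m_k]_1+\|m_k'\|_{L^1}\le C\Lambda^{-k}$; for $k\ge1$ the first term is controlled by $\|m_k\|_{H^2}$. By \eqref{eq.high} and \eqref{eq.low},
\begin{equation}\label{eq.dec}
R=\chi D+\big(m_0\widehat K_0+\chi\widehat E_1\big)+\sum_{k\ge1}m_k\widehat K_k+\chi\Theta+\chi\zeta(D+\Theta)\widehat E_1 .
\end{equation}
The term $\chi D$ is even in $\lambda$ and drops out of $\widehat E$.

\emph{Proof of \eqref{eq.ker}.} We must show that $[\widehat E]_0\le C/|x-y|$ and $[\widehat E']_0\le C$.

For the terms containing $K_k$, and for $\chi\widehat E_1$, the first bound is \eqref{eq.X}. When $k\ge1$, the support property gives $[\widehat K_k]_1\le(1+\delta^{-1})\tn{K_k}$, and the second bound follows. For $K=K_0$ or $K=E_1$, the only term of the derivative not covered by \eqref{eq.X} is
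\[
\chi'(\lambda)\big(\widehat K(\lambda)-\widehat K(-\lambda)\big)=\lambda\chi'(\lambda)\int_{-1}^1\widehat K'(s\lambda)\,ds,
\]
whose $[\cdot]_0$ norm is at most $C\tn K$.

By Proposition \ref{prop.low} and Lemma \ref{lem.D}, the last two terms of \eqref{eq.dec} have bounded $[\cdot]_1$ norm. Their $[\cdot]_0$ norm is at most $C\xx^{-1}\langle y\rangle^{-1}\le C/|x-y|$.

\emph{Proof of \eqref{eq.sin}.} Recall Hardy's inequality
\[
\int\frac{|g(y)|}{|x-y|}\,dy\le\|\nabla|g|\,\|_{L^1}.
\]
With \eqref{eq.X}, it bounds $\int|K(t)g(x)|\,dt$ for $K\in\cX$. Let $m=\widehat\mu$, so that $\|t\mu\|_{L^\infty}\le\|m'\|_{L^1}$. Writing $t=(t-s)+s$ in the convolution, we find
\begin{equation}\label{eq.conv}
|t|\,|(\mu*K)(t)g(x)|\le C\big([m]_0+\|m'\|_{L^1}\big)\tn K\,\|\nabla|g|\,\|_{L^1}.
\end{equation}
This handles $\chi\widehat E_1$ and all the terms $m_k\widehat K_k$.

For the last term of \eqref{eq.dec}, apply \eqref{eq.conv} at the point $z$, with $m=\chi\zeta(D+\Theta)(x,z)$. This $m$ has fixed compact support and $[m]_1\le Ce^{-|z|}(1+|x-z|^{-1})$, which is integrable in $z$ uniformly in $x$. Finally, the inverse transform of $\chi\Theta$ is bounded by $Ce^{-|y|}/|t|$, and Hardy's inequality applies again. This proves \eqref{eq.sin} for a.e. $t$, hence for all $t\ne0$ by continuity in $L^2$.

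\emph{Proof of \eqref{eq.cos}.} For $0<t<t'$,
\[
\big(\cos(t\sqrt H)-\cos(t'\sqrt H)\big)P_cf=\int_t^{t'}E(s)Hf\,ds .
\]
By \eqref{eq.ker}, the right side is bounded by $Ct^{-1}\|Hf\|_{L^1}$; here we approximate $Hf$ by test functions in $H^{-1}\cap L^1$. As $t'\to\infty$, $\cos(t'\sqrt H)P_cf$ tends weakly to $0$.

\emph{Proof of \eqref{eq.half}.} By \eqref{eq.stone} the kernel is
\[
\frac1{\pi i}\int_0^\infty e^{it\lambda}\varphi(2^{-j}\lambda)\widehat E(\lambda)\,\lambda\,d\lambda .
\]
We have $|\widehat E'|\le C$ and $|\widehat E|\le C|\lambda|$, so one integration by parts gives the bound. For $|\lambda|\ge2\Lambda$, these two inequalities and Stone's formula follow from Proposition \ref{prop.high} alone, without (S).

\emph{Proof of \eqref{eq.schr}.} For $\operatorname{Re}s>0$ and real $\rho$,
\begin{equation}\label{eq.gauss}
\frac1{\pi i}\int_\R e^{-s\lambda^2+i\lambda\rho}\lambda\,d\lambda=\frac{\rho}{2\sqrt\pi s^{3/2}}\,e^{-\rho^2/4s}=:k_s(\rho).
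\end{equation}
So $e^{-sH}P_c$ has kernel $\frac12\int k_s(\rho)E(d\rho,x,y)$, which is $O(|s|^{-3/2})$ by \eqref{eq.ker}. Let $s\to it$. \qed

\section{Proof of Theorem \ref{th.2}}

The field $(M,0,0)$ belongs to $\cA$. By Section \ref{sec.self}, $|M|\le CJ(\nabla M)$ and $|M|^2\in\cL_0$. Hence $M$ is $\D$-bounded with relative bound zero, and $\D_M=\D+M$ is self-adjoint on $H^1$. As in \cite{DF}, we square it. The operator $\D_M^2$ has the form \eqref{eq.H} with the Hermitian potentials
\[
A_j=\tfrac12(\alpha_jM+M\alpha_j),\qquad V=M^2-\sum_jA_j^2-\tfrac i2\sum_j[\alpha_j,\partial_jM].
\]
This is a direct computation for smooth $M$, and it extends to the quadratic forms by approximation. We have $A\in\cA$ and $V\in\cK_0$, with small norms if $\|\nabla M\|_\cL$ is small. Theorem \ref{th.1} applies, with $P_c=I$ since $H\ge0$. Moreover
\[
e^{-it\D_M}f=\cos(t\sqrt H)f-iE(t)\D_Mf .
\]
By \eqref{eq.cos}, and by \eqref{eq.sin} applied to mollifications of $\D_Mf$, this is at most
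\[
C|t|^{-1}\big\|\,|\nabla^2f|+|M||\nabla f|+(|\nabla M|+|M|^2)|f|\,\big\|_{L^1}.
\]
Now $|\nabla f|\le CJ(\nabla^2f)$ and $|f|\le C|x|^{-1}*|\nabla^2f|$, while $|x|^{-2}*|x|^{-2}=C|x|^{-1}$. So the last norm is at most $C(1+\|\nabla M\|_\cK+\||M|^2\|_\cK)\|\nabla^2f\|_{L^1}$. \qed

\section{Proof of Theorem \ref{th.3}}

Fix a line $\ell$, and a function $a\in C_0^\infty(\{b>0\}\setminus\ell)$ with $0\le a\le b/2$. Take distinct points $x,y\in\ell$, outside a ball $\Omega$ that contains the support of $a$. Put
\[
r_1=|z-y|,\quad r_2=|x-z|,\quad\rho=r_1+r_2,\quad\omega'=\frac{z-y}{r_1},\quad\omega=\frac{x-z}{r_2}.
\]
Off $\ell$, the vectors $\nabla\rho=\omega'-\omega$ and $\omega+\omega'$ are nonzero and orthogonal. Define
\[
A_t(z)=\frac{2t\,a(z)}{\rho|\omega-\omega'|}\,\frac{\omega+\omega'}{|\omega+\omega'|}\cos\frac{\rho^2}{4t}.
\]
In what follows $t\downarrow0$, and the constants may depend on $a,x,y$. We have $|A_t|+|\dv A_t|=O(t)$ and $\|A_t\|_{C^\alpha}=O(t^{1-\alpha})$. On the support of $a$ we have $|\curl A_t|\le a+O(t)\le b$. So $A_t$ is admissible for small $t$.

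Let $H=-\nabla_{A_t}^2=-\Delta+W$. The classical bounds
\[
\|1_\Omega R_0(\lambda)1_\Omega\|\le C\langle\lambda\rangle^{-1},\qquad\|1_\Omega\nabla R_0(\lambda)1_\Omega\|\le C
\]
on $L^2$ give $\|WR_01_\Omega\|=O(t)$. A Neumann series then gives $\|1_\Omega R(\lambda)1_\Omega\|\le C\langle\lambda\rangle^{-1}$ up to the real axis. Also, $W$ applied to $R_0(\cdot,x)$ or $R_0(\cdot,y)$ has $L^2$ norm $O(t\langle\lambda\rangle)$. From $R=R_0-R_0WR_0+R_0WRWR_0$ we obtain
\begin{align*}
R(\lambda)(x,y)={}&\frac{e^{i\lambda|x-y|}}{4\pi|x-y|}-\lambda\int\frac{A_t\cdot(\omega+\omega')}{16\pi^2r_1r_2}e^{i\lambda\rho}\,dz\\
&+\int_\Omega f_t\,e^{i\lambda\rho}\,dz+O(t^2\langle\lambda\rangle),
\end{align*}
where $f_t=O(t)$ does not depend on $\lambda$.

Insert this in $e^{-sH}(x,y)=\frac1{\pi i}\int e^{-s\lambda^2}R(\lambda)(x,y)\lambda\,d\lambda$, with $s=t^{13/6}+it$, and use \eqref{eq.gauss}. The first term has modulus at most $(4\pi t)^{-3/2}$. The third is $O(t^{-1/2})$, and the fourth is $O(t^{2-13/4})=o(t^{-3/2})$.

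In the second term, $\lambda e^{i\lambda\rho}$ is replaced by $-ik_s'(\rho)$. Since $1/s=1/(it)+O(t^{1/6})$,
\[
k_s'(\rho)=-\frac{\rho^2e^{i\rho^2/4t}}{4\sqrt\pi\,(it)^{5/2}}\,(1+o(1)).
\]
Also $\cos(\rho^2/4t)e^{i\rho^2/4t}\to1/2$ weakly on the support of $a$, because $\nabla\rho\ne0$ there.

By the diamagnetic inequality, $e^{-t^{13/6}H}$ is a contraction on $L^1$. Hence $|e^{-sH}(x,y)|\le C(A_t)t^{-3/2}$, and we conclude that
\[
\liminf_{t\downarrow0}C(A_t)\ge\frac1{64\pi^{5/2}}\int\frac{\rho\,|\omega+\omega'|}{r_1r_2|\omega-\omega'|}\,a\,dz-(4\pi)^{-3/2}.
\]
Let $x,y$ go to infinity along $\ell$, symmetrically and in opposite directions. The integral tends to $2\int a/\dist(z,\ell)\,dz$. Taking the supremum over $a$ and $\ell$ gives the lower bound $(64\pi^{5/2})^{-1}\|b\|_\cL-(4\pi)^{-3/2}$. Since $C(0)=(4\pi)^{-3/2}$, the theorem follows. \qed

\section{Proof of Theorem \ref{th.4}}

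We follow the scheme of \cite{DF}, with better bounds for the derivative of the resolvent. Write $H=-\Delta+W$, where $W=-2iA\cdot\nabla+b$ and $|b|\le CC_0/(|x|w_\beta)$. Thus $\|b\|_{X_0}+\|\xx^{-1}b\|_{X_1}\le CC_0$. All the estimates below are uniform in $\im\lambda>0$, and we pass to the real axis at the end.

Let $\|f\|_*=\|w_\beta^{-1/2}f\|_{L^2}$. By \cite{BRV} (see also \cite[Section 3]{DF}),
\begin{equation}\label{eq.brv}
\|\lambda R_0f\|_*+\|\nabla R_0f\|_*\le C\|f\|_{X_0}.
\end{equation}
The Cauchy--Schwarz inequality gives
\[
\|R_0f\|_{L^\infty}\le C\|f\|_{X_0},\qquad\|\xx R_0f\|_{L^\infty}+\|R_0'f\|_{L^\infty}\le C\|f\|_{X_1},
\]
where $R_0'=\partial_\lambda R_0$ has kernel $ie^{i\lambda|x-y|}/4\pi$. Hence $WR_0$ has norm $O(C_0)$ on $X_0$ and on $X_1$, and $R=R_0(I+WR_0)^{-1}$ is bounded from $X_0$ to $L^\infty$.

The kernel of $\nabla R_0'$ is $-\lambda(x-y)R_0(x,y)$. Therefore
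\begin{equation}\label{eq.WR}
\|WR_0'f\|_{X_0}\le C\big(\|\lambda R_0f\|_*+\|\lambda R_0(xf)\|_*\big)+\|bR_0'f\|_{X_0}\le C\|f\|_{X_1}.
\end{equation}
So $R'=(R_0'-RWR_0')(I+WR_0)^{-1}$ is bounded from $X_1$ to $L^\infty$. Writing $(I+WR_0)^{-1}=I-(I+WR_0)^{-1}WR_0$, we also get
\begin{equation}\label{eq.Rp}
|R'g(x)|\le|R_0'g(x)|+C\|WR_0'g\|_{X_0}+C\|WR_0g\|_{X_1}.
\end{equation}

We claim that each term on the right of \eqref{eq.Rp} has norm at most $C\|g\|_{X_2}$ in $L^2(d\operatorname{Re}\lambda)$. The integral of $\langle y\rangle^{-3}$ over a sphere $\{|y-x|=r\}$ is at most $C\min(1,r^2\xx^{-2})$. Plancherel's theorem in $r$ and the Cauchy--Schwarz inequality on each sphere give
\[
\|R_0'g(x)\|_{L^2_\lambda}+\xx\|R_0g(x)\|_{L^2_\lambda}\le C\|g\|_{X_2}.
\]
Next, a free wave with data $(0,f)$ satisfies $\int\!\!\int_{|x|<r}|\nabla_{t,x}u|^2\le Cr\|f\|_{L^2}^2$, by Huygens' principle and conservation of energy. Summing over dyadic $r$ and using Plancherel's theorem, we see that the left side of \eqref{eq.brv} has $L^2_\lambda$ norm at most $C\|f\|_{L^2}$. Apply this to $f=g$ and $f=xg$, and use the first inequality in \eqref{eq.WR}. The claim follows.

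Finally, let $\tilde\varphi_j$ be a dyadic cutoff equal to $1$ on the support of $\varphi_j$. Then
\[
E(t)g_j=\frac1{\pi i}\int_\R\sin(t\lambda)\tilde\varphi_j(|\lambda|)R(\lambda)g_j\,d\lambda .
\]
One integration by parts gives
\[
|t|\,|E(t)g_j(x)|\le C\|g_j\|_{X_0}+C\int_{|\lambda|\le C2^j}|R'(\lambda)g_j(x)|\,d\lambda .
\]
The uniform bound for $R'$ yields $2^j\|g_j\|_{X_1}$, and the $L^2_\lambda$ bound yields $2^{j/2}\|g_j\|_{X_2}$. \qed

\appendix
\section{The space $\cL_0$}

\emph{Examples.} If $f$ is supported in a ball of radius $r$, H\"older's inequality gives
\begin{equation}\label{eq.Lp}
\|f\|_\cL\le C_pr^{2-3/p}\|f\|_{L^p},\qquad p>2 .
\end{equation}
Summing over dyadic shells, we see that $f\in\cL_0$ whenever $|f|\le C/(|x|w_\beta)$. Hardy's inequality in the planes orthogonal to $\ell$ gives $\|f\|_\cL\le\|\nabla f\|_{L^1}$ for test functions. These facts justify the three cases of Remark \ref{rem.class}.

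\emph{Proof of \eqref{eq.J}.} The first inequality follows by taking $\ell$ through $x$. The second follows from $\int_\ell|x-z|^{-2}\,ds(x)=\pi/\dist(z,\ell)$.

For the third, let $d=\dist(\cdot,\ell)$. The mean of $1/d$ over any ball centred at $x$ is at most $C/d(x)$. Hence $\int k(|z-x|)\,dz/d(z)\le Cd(x)^{-1}\int k(|z|)\,dz$ for decreasing $k\ge0$. Where $|x-z|\le|y-z|$, we bound $|x-z|^{-2}|y-z|^{-2}$ by $k(|z-x|)$ with $k(r)=r^{-2}\max(r,|x-y|/2)^{-2}$. By symmetry,
\[
\int\frac{dz}{|x-z|^2|y-z|^2d(z)}\le\frac C{|x-y|}\Big(\frac1{d(x)}+\frac1{d(y)}\Big).
\]
Integrating against $|f(x)||f(y)|$ gives $\|(Jf)^2\|_\cL\le C\|f\|_\cK\|f\|_\cL$.

\emph{Approximation in $\cA$.} Let $A\in\cA$ and $f=|\curl A|+|\dv A|$. The field reconstructed from $\curl A$ and $\dv A$ by the Helmholtz formula is bounded by $CJf$. By \eqref{eq.J}, its mean over $\{|x|<r\}$ is $O(1/r)$. Its difference with $A$ is harmonic with vanishing means at infinity, hence zero. So $|A|\le CJf$. The same formula shows that the Coulomb potential of a divergence free $B\in\cL_0$ is in $\cA$.

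Translations are continuous on $\cL_0$, so after mollifying we may assume that $A$ is smooth. Let $\chi_r$ be a cutoff at radius $r$. Then
\[
\|A-\chi_rA\|_\cA\le C\|1_{|x|\ge r}f\|_\cL+Cr^{-1}\|1_{r\le|x|\le2r}Jf\|_\cL .
\]
Integrating first along lines parallel to $\ell$, we see that the right side is at most $C\|f\|_\cL$, uniformly in $r$. It tends to $0$ when $f$ is a test function, hence for every $f\in\cL_0$.

\end{document}
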